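\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{Big classes on jet bundles and curves in hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Griffiths and Vojta predicts that the canonical class of a manifold has asymptotically nonpositive degree along every Zariski dense entire curve. The first main result of this paper proves this for all modifications of hyperk\"ahler manifolds with trivial Picard group, and of their products. We use a transcendental big class on a jet bundle, whose non-K\"ahler locus is harmless because the jet bundle has almost no subvarieties. The second main result is an algebraic version of the inequality. It holds for all curves of bounded gonality on a very general polarized manifold of $K3^{[n]}$-type and of large degree. We deduce that the fibres of all rational fibrations of such a manifold have large covering gonality. In particular, in every dimension the fibering gonality tends to infinity with the degree.
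\end{abstract}

\maketitle

\section{Introduction}

\subsection{Big classes and entire curves}

A $(1,1)$-class on a compact K\"ahler manifold is \emph{big} if it contains a K\"ahler current. Witt Nystr\"om \cite{WN} showed that the derivative of the volume of a big class in the direction of a smooth hypersurface meeting its K\"ahler locus is given by the restricted volume, just as for line bundles. Transcendental Morse inequalities have since been proved in \cite{Tos,LMMQ}. Such results allow one to run algebraic arguments on manifolds with very few subvarieties. There the arguments can give more than in the algebraic case, since a base locus has nowhere to be. We apply this idea to curves.

For $f:\C\to Y$ holomorphic and $\theta$ a closed real $(1,1)$-form on $Y$, put
$$T_f(\rho,\theta):=\int_1^\rho\frac{dt}{t}\int_{|z|<t}f^*\theta .$$
Up to $O(1)$ this depends only on the class of $\theta$. If $Z$ is a closed subspace not containing $f(\C)$, then $T_f(\rho,Z)$ is defined by the divisor to which $Z$ pulls back on a log resolution. It is the sum of the proximity function and the counting function of $Z$.

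The conjectural \emph{second main theorem} of Griffiths and Vojta \cite{Gri,Voj} says that if $f$ has Zariski dense image, $D$ is a simple normal crossing divisor and $\omega$ is K\"ahler, then for every $\epsilon>0$
\begin{equation}\label{GV}
T_f(\rho,K_Y+D)\leq N^{(1)}_f(\rho,D)+\epsilon T_f(\rho,\omega)
\end{equation}
for $\rho$ outside a set of finite measure. Here $N^{(1)}$ counts the points of $f^{-1}(D)$ without multiplicity.

By a \emph{hyperk\"ahler manifold} we mean a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$.

\begin{thmA}
Let $(X,\omega)$ be a finite product of hyperk\"ahler manifolds with trivial Picard groups, and let $f:\C\to X$ have Zariski dense image. For every closed subspace $Z\subsetneq X$ and every $\epsilon>0$,
$$T_f(\rho,Z)\leq\epsilon T_f(\rho,\omega)$$
outside a set of finite measure. On every K\"ahler modification $Y$ of $X$ the inequality \eqref{GV} holds for all $D$, even without the counting function.
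\end{thmA}

For example, $X$ can be a very general manifold of \emph{$K3^{[n]}$-type}, that is, a very general deformation of the Hilbert scheme of $n$ points on a K3 surface. Such a manifold contains nonconstant entire curves \cite{Ver15}, and all of them are Zariski dense \cite{Ver98}.

\subsection{Curves of bounded gonality}

Now let $(X,H)$ be a projective manifold of $K3^{[n]}$-type with a primitive ample class. The case $n=1$ is that of K3 surfaces. Let $q$ be the Beauville--Bogomolov form. For an irreducible curve $C\subset X$ we put
$$\deg C:=\frac{H\cdot C}{\sqrt{q(H)}} .$$
The genus $g(C)$ and the gonality of $C$ are those of its normalization. We call $(X,H)$ \emph{very general} if it is very general in a component of the moduli space of polarized manifolds.

When $q(H)$ is large, $(X,H/\sqrt{q(H)})$ resembles a K\"ahler manifold without line bundles. A curve of gonality $r$ is a rational curve in $\Sym^rX$, and the inequality \eqref{GV} on a smooth model of $\Sym^rX$ takes the following form.

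\begin{thmB}
Given $n,r\geq1$ and $\epsilon>0$, there is a number $d_0$ with the following property. If $(X,H)$ is very general of $K3^{[n]}$-type and $q(H)\geq d_0$, then every irreducible curve $C\subset X$ of gonality at most $r$ satisfies
\begin{enumerate}
\item $\mult_xC\leq\epsilon\deg C$ for all $x\in X$, if $n=1$;
\item $g(C)-1\leq\epsilon\deg C$, if $n\geq2$.
\end{enumerate}
\end{thmB}

There is no exceptional set, and no restriction on the class or the singularities of $C$.

\subsection{Rational fibrations}

The \emph{covering gonality} of a projective variety is the least gonality of a curve through a general point. The \emph{fibering gonality} of $X$ is the least gonality of the general fibre of a rational fibration of $X$ in curves \cite{Voi}.

\begin{thmC}
Given $n,r\geq1$, there is a number $d_0$ with the following property. Let $(X,H)$ be very general of $K3^{[n]}$-type with $q(H)\geq d_0$. Let $X\dashrightarrow V$ be any dominant rational map with irreducible general fibre and $0<\dim V<2n$. Then the general fibre has covering gonality greater than $r$.

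In particular the fibering gonality of $X$ tends to infinity with $q(H)$.
\end{thmC}

The proofs do not give an explicit value of $d_0$. They also do not prove \eqref{GV} on any fixed projective manifold, since $d_0$ depends on $\epsilon$.

\subsection{On the proofs}

There are three steps.

\subsubsection*{Step 1: A big class} Let $\xi$ be the tautological class on the projectivized bundle of $k$-jets of curves in a compact K\"ahler manifold $(Y,\omega)$. Demailly's curvature computation shows that, for $k$ large and a suitable $a>0$, the class
$$\beta=\xi+a(\epsilon[\omega]-K_Y)$$
has a positive Morse integral. A curve whose jets do not lie in the polar set of a positive current in $\beta$ satisfies the desired inequality.

\subsubsection*{Step 2: No differential equations} In the algebraic setting the polar set is an unknown differential equation, and the argument stops here. We show that a hyperk\"ahler manifold without line bundles carries no such equation, of any order. This gives Theorem A.

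\subsubsection*{Step 3: Specialization} Polarized manifolds of unbounded degrees can be placed on hypersurfaces of one Kuranishi space, in such a way that the classes $H/\sqrt{q(H)}$ converge to a K\"ahler class. A curve that violates the inequality lifts to a subvariety of the jet bundle of \emph{bounded} volume. On all but finitely many of the hypersurfaces, this subvariety deforms to the very general nonalgebraic fibre, where Step 2 applies. This gives Theorem B. Theorem C follows because the base locus of a fibration forces the curves in its fibres to have large genus or large multiplicities.

\subsection{Related work}

\subsubsection{Entire curves} Second main theorems of the form \eqref{GV} are known for curves and for abelian and semiabelian varieties \cite{Yam,NWY}, where the tangent bundle or its logarithmic version is trivial. Jet differentials were introduced in this generality by Green--Griffiths \cite{GG}. Step 1 is Demailly's computation \cite{Dem11}, with a K\"ahler form in place of the curvature of an ample line bundle. We repeat it because we need it uniformly in families.

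\subsubsection{Very general hyperk\"ahler manifolds} For $1$-jets on a very general hyperk\"ahler manifold, Step 2 is due to Anella--H\"oring \cite{AH}. They also used it to study the cotangent bundles of K3 surfaces of large degree. The use of Rosenlicht's theorem on manifolds without meromorphic functions is familiar from the theory of geometric structures, see Dumitrescu \cite{Dum}.

\subsubsection{Measures of irrationality} Ein--Lazarsfeld \cite{EL} showed that the least \emph{genus} of a pencil on a K3 surface of Picard rank one grows like $\sqrt{q(H)}$. Inequality \eqref{konno} below is of the same kind as theirs. Lower bounds for the fibering gonality of hyperk\"ahler manifolds that do not depend on the degree were found by Voisin \cite{Voi}, see also Bai \cite{Bai}. The fibering gonality is a lower bound for the degree of irrationality, whose unboundedness for K3 surfaces was predicted in \cite{BDELU}. For very general abelian surfaces both invariants are bounded \cite{Che}, so the analogue of Theorem C fails for them.

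\section{Preliminaries}

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and usually omit pullbacks from the notation. Resolutions of singularities are the functorial ones \cite{Wlo}. They are projective, they are isomorphisms over the smooth locus, and they turn a family which is locally a product into a smooth family.

\subsection{Morse inequalities}

The \emph{Morse integral} of a smooth closed real $(1,1)$-form $\theta$ on a compact manifold $M$ of dimension $m$ is the integral of $\theta^m$ over the set where $\theta$ has at most one negative eigenvalue. It depends continuously on $\theta$.

\begin{theorem}\label{morse}
Let $M$ be compact K\"ahler and let $\theta$ have positive Morse integral. Then $[\theta]$ is big in each of the following cases:
\begin{enumerate}
\item $[\theta]$ is a real combination of Chern classes of line bundles;
\item the base of the maximal rationally connected quotient of $M$ has a smooth K\"ahler model with trivial canonical bundle.
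\end{enumerate}
\end{theorem}

Case (1) follows from \cite{Dem85} by rational approximation. Case (2) is contained in the unconditional Theorem 0.3 of the preprint \cite{LMMQ}. We use (2) only for Theorem A.

\subsection{Lelong numbers}

For a closed positive $(1,1)$-current $T$ let $E_c(T)$ be the analytic set where its Lelong number is at least $c$. We need two results of Demailly \cite[Thm.~1.1 and \S7]{Dem92}, see also \cite[\S10]{Dem93}.

\begin{theorem}\label{lelong}
Let $(M,\omega)$ be compact K\"ahler of dimension $m$, with bisectional curvature bounded below by $-b$, where $b>0$. Let $T$ be a closed positive current in a class $\beta$.
\begin{enumerate}
\item If $T\geq\eta\omega$ and $R$ is an irreducible curve not contained in $E_c(T)$, then $\beta\cdot R\geq(\eta-bc)\,\omega\cdot R$.
\item Fix $y\in M$ and put $c_l:=\inf\{c>0:\operatorname{codim}_yE_c(T)\geq l\}$, so that $0=c_1\leq\dots\leq c_{m+1}=\nu_y(T)$. If $c_l<c<c_{l+1}$ and $Z$ is a component of $E_c(T)$ of codimension $l$ through $y$, then
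$$\prod_{i\leq l}(c-c_i)\int_Z\omega^{m-l}\leq\int_M\prod_{i\leq l}(\beta+bc_i\omega)\wedge\omega^{m-l}.$$
\end{enumerate}
\end{theorem}

The same paper shows that a big class contains a K\"ahler current with analytic singularities.

\subsection{Very general manifolds of $K3^{[n]}$-type}

Let $X$ be very general in the Kuranishi space of a manifold of $K3^{[n]}$-type. Then $\Pic X=0$, and $X$ has no proper subvariety of positive dimension \cite{Ver98}. The only Hodge isometries of $H^2(X,\mathbb Z)$ are $\pm1$. A bimeromorphic self-map therefore acts trivially on $H^2$, so it is an automorphism, and it is the identity by \cite[Prop.~10]{Bea} and \cite[Thm.~2.1]{HT}.

\begin{lemma}\label{product}
For such an $X$, every irreducible subvariety $Z\subsetneq X^r$ is contained in a set $\{x_i=x_j\}$ with $i\neq j$, or in a set $\{x_i=\mathrm{const}\}$.
\end{lemma}

\begin{proof}
Project $Z$ to a minimal set of factors onto whose product it does not surject. If this set is a single factor we are done. So we may assume that $r\geq2$ and that every projection $Z\to X^{r-1}$ is onto. Its general fibres are proper analytic subsets of $X$, hence finite. As $X^{r-1}$ is simply connected and has no divisors, purity of the branch locus shows that these projections are bimeromorphic.

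Thus $Z$ is the graph of a meromorphic map $h:X^{r-1}\dashrightarrow X$ which is generically finite in each variable. So $h^*\sigma=\sum_{i<r}\lambda_i\sigma_i$ with all $\lambda_i\neq0$. Since $h^*\sigma$ has rank at most $2n$, we get $r=2$. Then $h$ is bimeromorphic, so it is the identity.
\end{proof}

\subsection{Jet bundles}

Let $Y$ be a compact K\"ahler manifold of dimension $N$, and let $J_kY\to Y$ be the bundle of $k$-jets of germs $g:(\C,0)\to Y$. A chart of $Y$ gives fibre coordinates $\eta_s=g^{(s)}(0)\in\C^N$ for $1\leq s\leq k$. Rescaling the source defines a $\C^*$-action, of weight $s$ on $\eta_s$. The quotient $P_kY$ of the set of nonconstant jets is a bundle of weighted projective spaces. It is smooth where $\eta_1\neq0$.

Fix a sufficiently divisible multiple $p$ of $k!$. The polynomials of weight $p$ embed $P_kY$ in a projective bundle over $Y$. We write $\OO(p)$ for the restriction of the hyperplane bundle, and put $\xi:=c_1(\OO(p))/p$. Let $M_kY\to P_kY$ be the resolution. It is projective over $Y$, hence K\"ahler.

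\section{Step 1: A big class}

Let $\omega$ be a K\"ahler form on $Y$, let $\nabla$ be its Chern connection, and let $\kappa\in c_1(K_Y)$ be the induced curvature form. For a jet $g$ put $\zeta_s:=\nabla^{s-1}g'(0)$, and for $\delta>0$ put
$$\Psi_\delta:=\sum_{s=1}^k|\delta^{s-1}\zeta_s|^{2p/s}.$$
This is a hermitian expression with smooth coefficients in the monomials of weight $p$. It therefore defines a smooth metric on $\OO(-p)$ over $M_kY$, and $\theta_\delta:=\frac1p dd^c\log\Psi_\delta$ represents $\xi$.

\begin{proposition}\label{big}
Let $\epsilon>0$ and $a:=\frac1{Nk}\sum_{s\leq k}\frac1s$. If $k$ is large and then $\delta$ is small, the form
$$\theta:=\theta_\delta+a(\epsilon\omega-\kappa)$$
has positive Morse integral on $M_kY$. The same $k$ and $\delta$ can be used for all $(Y,\omega)$ in a compact family.
\end{proposition}

\begin{proof}
In a chart, $\zeta_s=\eta_s+Q_s$, where $Q_s$ is a polynomial of weight $s$ in $\eta_1,\dots,\eta_{s-1}$ with smooth coefficients. Every monomial of $Q_s$ has ordinary degree $d\geq2$. Apply the automorphism $\eta_s\mapsto\delta^{1-s}\eta_s$. In $\delta^{s-1}\zeta_s$, such a monomial then has the factor $\delta^{d-1}$. So after this change of variables $\Psi_\delta$ converges smoothly, as $\delta\to0$, to the function $\Psi_0=\sum|\eta_s|_\omega^{2p/s}$ on $T_Y^{\oplus k}$. The integrals of the Morse density along the fibres converge uniformly, and it suffices to treat $\Psi_0$.

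Put $x_s:=|\eta_s|^{2p/s}/\Psi_0$ and $u_s:=\eta_s/|\eta_s|$. In a normal frame at a point of $Y$ we have
$$\tfrac1p dd^c\log\Psi_0+a(\epsilon\omega-\kappa)=\omega_{\rm fib}+A,\qquad A:=\sum_s\frac{x_s}{s}\gamma(u_s)+a(\epsilon\omega-\kappa).$$
Here $\omega_{\rm fib}$ is vertical and positive almost everywhere, $A$ is horizontal, and $\gamma(u)=-\langle\Theta u,u\rangle$ with $\Theta$ the curvature form of $T_Y$. The mean of $\gamma$ over the unit sphere is $\kappa/N$.

Normalize $\omega_{\rm fib}^{Nk-1}$ to a probability measure on the fibre. It is invariant under $U(N)^k$, so the $u_s$ are uniform, independent of each other and independent of $x$. The moment map of the diagonal torus has components $x_s|u_{s,i}|^2/s$, and it is uniformly distributed on its image. Hence $x$ has density proportional to $\prod x_s^{N-1}$ on the simplex $\sum x_s=1$. In particular $\mathbb E x_s=1/k$ and $\mathbb E x_s^l=O(k^{-l})$ for each $l$, and distinct $x_s$ are negatively correlated. Now
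$$A-a\epsilon\omega=\sum_s\frac{x_s}{s}\Big(\gamma(u_s)-\frac\kappa N\Big)+\Big(\sum_s\frac{x_s-1/k}{s}\Big)\frac\kappa N .$$
It follows that $\mathbb E|A-a\epsilon\omega|^2=O(k^{-2}\sum s^{-2})$. Since $ak\to\infty$, we get $A/a\to\epsilon\omega$ in $L^2$. Minkowski's inequality shows that $A/a$ is bounded in $L^{2N}$. Therefore
$$\mathbb E\big[\mathbf 1_{\{A\text{ has at most one negative eigenvalue}\}}\,(A/a)^N\big]\longrightarrow\epsilon^N\omega^N,$$
at a rate that depends only on $N$, $\epsilon$ and a bound for the curvature. The Morse integral is a positive multiple of the integral of the left hand side over $Y$.
\end{proof}

\section{Step 2: No differential equations}

In this section $X=X_1\times\dots\times X_r$, where $X_i$ is hyperk\"ahler of dimension $2n_i$ and $\Pic X_i=0$. Then $\Pic X=0$. So $X$ has no divisors and no nonconstant meromorphic functions. We assume $k\geq2$.

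\begin{definition}
The jet of a germ $g=(g_1,\dots,g_r)$ is \emph{regular} if $g_i'(0)\neq0$ for every $i$.
\end{definition}

\begin{theorem}\label{noODE}
An irreducible subvariety $Z\subsetneq P_kX$ which dominates $X$ contains no regular jet.
\end{theorem}

Let $G_i$ be the group of $k$-jets of symplectomorphisms of the germ $(\C^{2n_i},0)$, and let $G:=\prod G_i$. This connected algebraic group is an extension of $\Sp:=\prod\Sp(2n_i,\C)$ by a unipotent group. Its Lie algebra is
$$\mathfrak g=\bigoplus_i\bigoplus_{j=2}^{k+1}\mathcal P_i^j,$$
where $\mathcal P_i^j$ is the space of homogeneous Hamiltonians of degree $j$ on $\C^{2n_i}$. These spaces are pairwise nonisomorphic irreducible $\Sp$-modules.

The $k$-jets of products of Darboux charts form a principal $G$-bundle $\mathcal F\to X$. For an algebraic $G$-module $V$ let $V_X$ be the associated vector bundle. Its sections are the equivariant holomorphic maps $\mathcal F\to V$. The following lemma extends the Bochner principle to jets.

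\begin{lemma}\label{bochner}
Every equivariant holomorphic map $s:\mathcal F\to V$ is constant.
\end{lemma}

\begin{proof}
The Zariski closure $W$ of $s(\mathcal F)$ is an irreducible $G$-variety. An invariant rational function on $W$ gives a meromorphic function on $X$, so it is constant. By Rosenlicht's theorem $W$ has an open orbit $Gv$. Let $\Gamma$ be the stabilizer of $v$. Then $s^{-1}(v)$ is a $\Gamma$-reduction of $\mathcal F$ over a Zariski open set $U$, whose complement has codimension at least two. We must show that $\Gamma=G$.

\emph{First order.} By Chevalley's theorem, the image of $\Gamma$ in $\Sp$ is the stabilizer of a line $L$ in some $\Sp$-module $V'$. Composing $s$ with the rational map $gv\mapsto gL$ gives a meromorphic section of $\PP(V'_X)$, that is, a saturated subsheaf of rank one of $V'_X$. This subsheaf is a line bundle. It is trivial, so it is spanned by a holomorphic tensor. By the Bochner principle the tensor is parallel for a product of Ricci-flat metrics, and the holonomy group of such a metric is Zariski dense in $\Sp$. So $L$ is fixed by $\Sp$, and $\Gamma\to\Sp$ is onto.

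\emph{Second order.} Filter the Lie algebra of $\Gamma$ by order of vanishing, and let $\mathfrak h\subseteq\mathfrak g$ be the associated graded algebra. It contains all the $\mathcal P_i^2$, so its cubic part is a sum of some of the $\mathcal P_i^3$. Suppose that $\mathcal P_i^3$ is missing, and let $\mm$ be the maximal ideal of $(\C^{2n_i},0)$. The kernel of $\Gamma\to\Sp$ is unipotent, hence connected, and it acts trivially on $\mm/\mm^3$. As $\Sp$ is reductive, the map $\mm/\mm^3\to\mm/\mm^2$ has a $\Gamma$-equivariant splitting.

This gives a holomorphic splitting of the associated bundles over $U$, and then over $X$ by Hartogs' theorem. Its restriction to a copy of $X_i$ is a holomorphic connection on $T_{X_i}$. So the rational Chern classes of $X_i$ vanish \cite{Ati}. This contradicts Riemann--Roch, since $\chi(\OO_{X_i})=n_i+1$.

\emph{Higher order.} The Poisson brackets $\{\mathcal P_i^3,\mathcal P_i^j\}$ span a nonzero submodule of $\mathcal P_i^{j+1}$, hence all of it. Therefore $\mathfrak h=\mathfrak g$ and $\Gamma=G$.
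\end{proof}

\begin{proof}[Proof of Theorem \ref{noODE}]
We first check that $G$ acts transitively on regular jets. It is enough to consider one factor. The linear group is transitive on nonzero vectors $g'(0)$. For $j\geq2$, the time-one flow of a homogeneous Hamiltonian of degree $j+1$ fixes the derivatives of $g$ of order less than $j$. It adds to $g^{(j)}(0)$ a nonzero multiple of the value of the Hamiltonian vector field at $g'(0)$, and this value is arbitrary. Transitivity follows by induction on $j$.

Let $V$ be the $G$-module of jet polynomials of weight $lp$, with $l$ large. The polynomials vanishing on $Z$ form a coherent subsheaf of $V_X$, of some rank $e>0$, which cuts out the fibre $Z_x$ for general $x$. Its determinant is trivial, so it gives a section of $(\Lambda^eV)_X$. By Lemma \ref{bochner} this section is a $G$-invariant vector. So for general $x$ the proper closed subset $Z_x$ is $G$-invariant, and it misses the dense orbit of regular jets. Regularity is a Zariski open condition, and $Z$ is irreducible and dominates $X$. Hence $Z$ contains no regular jet at all.
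\end{proof}

\section{Proof of Theorem A}

The symbol $\|$ marks an inequality that holds for $\rho$ outside a set of finite measure. We write $\oint$ for the mean over the circle $|z|=\rho$. The lemma on logarithmic derivatives is usually proved with meromorphic functions. As we have none, we include a proof.

\begin{lemma}\label{LDL}
Let $(Y,\omega)$ be compact K\"ahler, let $g:\C\to Y$ be holomorphic and put $T:=T_g(\rho,\omega)$. Then
$$\oint\log^+\Psi_\delta(j_kg)\leq O(\log^+T+\log\rho)\quad\|.$$
\end{lemma}

\begin{proof}
For a curve $h$ in any compact K\"ahler manifold, concavity of the logarithm and two applications of Borel's growth lemma give
\begin{equation}\label{borel}
\oint\log^+|h'|\leq O(\log^+T_h+\log\rho)\quad\|.
\end{equation}
Pulling back functions embeds $J_kY$ in the vector bundle $V_k$ with fibres $\operatorname{Hom}(\mm_y/\mm_y^{k+1},\C^k)$. In a chart, the coordinates of $j_kg$ in $V_k$ are polynomials in $g',\dots,g^{(k)}$, and they include these derivatives. So it suffices to bound $m_k:=\oint\log^+|j_kg|$. For $k=1$ this is \eqref{borel}.

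View $h=j_kg$ as a curve in $\PP(V_k\oplus\OO)$. It misses the hyperplane at infinity, so $T_h=O(T+m_k+1)$ by the first main theorem. The formula for the Fubini--Study metric gives $|g^{(k+1)}|=O\big((1+|j_kg|)^2|h'|\big)$ in each of finitely many charts covering $Y$. By \eqref{borel},
$$m_{k+1}\leq O(m_k+\log^+T+\log\rho)\quad\|,$$
and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $Y\to X$ be a composition of blow-ups with smooth centres, and let $g$ be the lift of $f$. Choose a K\"ahler form $\omega_Y$ whose class is $[\omega]$ minus an effective exceptional $\mathbb R$-divisor. Then $T_g(\rho,\omega_Y)\leq T_f(\rho,\omega)+O(1)$.

Let $\theta$ be the form on $M:=M_kY$ given by Proposition \ref{big}. The general fibre of $M\to X$ is rational and $K_X$ is trivial, so Theorem \ref{morse}(2) applies. We get a $\theta$-psh function $u\leq0$ whose polar set is a proper analytic subset $\Sigma\subset M$.

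Since $f$ is Zariski dense, its general jet is regular. So $j_kg$ lifts to a curve $\tilde g:\C\to M$. This curve is not contained in a component of $\Sigma$ that fails to dominate $X$. By Theorem \ref{noODE} it is not contained in a component that dominates $X$ either. Thus $u\circ\tilde g\not\equiv-\infty$, and Jensen's formula gives $T_{\tilde g}(\rho,\theta)\geq-O(1)$.

On the other hand, $j_kg$ defines a nonzero holomorphic section of $\tilde g^*\OO(-p)$ with squared norm $\Psi_\delta(j_kg)$. So $T_{\tilde g}(\rho,\theta_\delta)\leq\frac1{2p}\oint\log\Psi_\delta(j_kg)+O(1)$. Together with Lemma \ref{LDL} this gives
$$T_g(\rho,K_Y)\leq\epsilon T_f(\rho,\omega)+O(\log^+T_f(\rho,\omega)+\log\rho)\quad\|.$$
The curve $f$ has infinite area, since otherwise it would extend to a rational curve. So the error term is $o(T_f)$.

As $X$ has no divisors, every prime divisor of $Y$ is exceptional and occurs in the effective divisor $K_Y=K_{Y/X}$. Hence every divisor $D'$ on $Y$ is bounded by a multiple of $K_Y$, and $T_g(\rho,D')\leq\epsilon T_f(\rho,\omega)\ \|$ for every $\epsilon>0$. Taking for $Y$ a log resolution of $Z$ proves the first assertion. Taking for $Y$ a model that dominates a given modification, and for $D'$ the pullback of its log canonical divisor, proves the second.
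\end{proof}

\section{Step 3: Specialization}

\subsection{One family for all degrees}

Fix $n$. Let $\mathcal M_j$ be a sequence of components of the moduli space of polarized manifolds of $K3^{[n]}$-type, with $q(H)$ strictly increasing.

\begin{lemma}\label{lattice}
After passing to a subsequence, there are a manifold $X_0$ of $K3^{[n]}$-type, a K\"ahler class $\alpha_0$ on $X_0$ and primitive classes $h_j\in H^2(X_0,\mathbb Z)$ such that
$$\alpha_j:=h_j/\sqrt{q(h_j)}\longrightarrow\alpha_0 ,$$
and such that $(X_t,h_j)\in\mathcal M_j$ for every small deformation $X_t$ of $X_0$ on which $h_j$ is ample.
\end{lemma}

\begin{proof}
The second cohomology lattice is $\Lambda=\Lambda_{K3}\oplus\mathbb Ze$ with $q(e)=2-2n$, where $e$ is omitted if $n=1$. By Eichler's criterion \cite[Lem.~3.5]{GHS}, a primitive vector is equivalent under $O(\Lambda)$ to $lv+l'e$. Here $0\leq l'<l\leq2n$, and $v$ is any primitive vector of $\Lambda_{K3}$ of a certain square $2d$. Put $y=\lfloor\sqrt d\rfloor$ and write $d=xy+x'(y+1)$ with $0\leq x'<y$. In a sum of two hyperbolic planes, the vector $v=(x,y,x',y+1)$ is primitive, has square $2d$ and has size $O(\sqrt d)$.

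So we can mark a member of each $\mathcal M_j$ in such a way that its polarization $h_j\in\Lambda$ has $\alpha_j$ bounded. The moduli space of marked manifolds has finitely many components \cite[\S7]{Mar}. After passing to a subsequence, these marked manifolds lie in one component $\mathfrak M$, and $\alpha_j\to\alpha_0$ with $q(\alpha_0)=1$.

By surjectivity of the period map \cite{Huy} there is an $X_0\in\mathfrak M$ whose period is very general in $\alpha_0^\perp$. Then $\Pic X_0\subset\mathbb R\alpha_0$, so the K\"ahler cone of $X_0$ is its positive cone \cite{Huy}. Conjugating the period if necessary, we arrange that $\alpha_0$ rather than $-\alpha_0$ is K\"ahler \cite[\S4]{Mar}. The last assertion holds because the locus in $\mathfrak M$ where $h_j$ is ample is connected \cite[\S7]{Mar}.
\end{proof}

Let $\mathcal X\to S$ be the Kuranishi family of $X_0$, with $S$ small, and fix a neighbourhood $S'\Subset S$ of the origin. Let $S_j\subset S'$ be the hypersurface where $h_j$ has type $(1,1)$. For $j$ large, $S_j$ is nonempty and $\alpha_j$ is K\"ahler along it. For very general $t\in S_j$ we have $\Pic X_t=\mathbb Zh_j$. In particular no two of these hypersurfaces have a common component.

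\subsection{Symmetric products}

Fix $r$. If $n\geq2$, put $B:=S$ and $X'_b:=X_b$. If $n=1$, put $B:=\mathcal X$, and for $b=(t,x)$ let $X'_b$ be the blow-up of $X_t$ at $x$, with exceptional curve $E$. We set $E=0$ if $n\geq2$. In both cases $B\to S$ is proper.

Let $Y_b\to\Sym^rX'_b$ be the resolution. The manifolds $Y_b$ form a smooth proper family over $B$. Let $F$ be an effective exceptional divisor such that $-F$ is relatively ample. Its support is the preimage of the set of nonreduced cycles.

A class $\gamma$ on $X'_b$ induces a class $\gamma^{(r)}$ on the symmetric product, which is K\"ahler if $\gamma$ is. So we can fix small constants $\lambda_0,\lambda_1>0$ such that
$$\alpha_Y:=(\alpha-\lambda_0E)^{(r)}-\lambda_1F$$
is K\"ahler for $\alpha=\alpha_0$ and all $b$ over the origin. Let $\mathcal K$ be the compact set of pairs $(b,\alpha)$, where $b$ lies over a point $t\in\overline{S'}$ and $\alpha$ is a $(1,1)$-class on $X_t$ in a small closed ball around $\alpha_0$. After shrinking $S$, Kodaira--Spencer stability gives K\"ahler forms in $\alpha$ and in $\alpha_Y$ that depend continuously on $(b,\alpha)\in\mathcal K$ in the smooth topology.

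Let $t\in S_j$, let $b$ lie over $t$, and take $\alpha=\alpha_j$. Let $C\subset X_t$ be an irreducible curve whose normalization has a map of degree $r$ to $\PP^1$. The general fibre of this map consists of $r$ distinct points of $X_t$. So the fibres define a curve $R:\PP^1\to Y_b$. We have $\alpha^{(r)}\cdot R=\deg C$, and $E^{(r)}\cdot R=\mult_xC$ if $n=1$. Hence
\begin{equation}\label{degree}
0<\alpha_Y\cdot R\leq\deg C-\lambda_1F\cdot R\leq\deg C .
\end{equation}

\subsection{The key inequality}

\begin{theorem}\label{key}
Let $\epsilon>0$. If $j$ is large and $t\in S_j$ is very general, then for all $b$ over $t$ and all $C$ as above,
$$K_{Y_b}\cdot R\leq\epsilon\deg C .$$
\end{theorem}

Choose $k$ and $\delta$ by Proposition \ref{big}, uniformly on $\mathcal K$. The manifolds $M_b:=M_kY_b$ form a smooth proper family. They carry the classes
$$\beta:=[\theta]=\xi+a(\epsilon\alpha_Y-K_{Y_b}).$$
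Choose K\"ahler forms $\omega_M$, depending continuously on $(b,\alpha)\in\mathcal K$, whose class is a large multiple of $\alpha_Y$ plus a relatively ample integral class.

Each point of $M_b$ lies over a cycle in $\Sym^rX_t$. Let $M_b^\circ$ be the open set of points that represent jets of $r$ distinct points of $X'_b\setminus E$, each moving with nonzero velocity.

\begin{definition}
An irreducible subvariety $Z\subseteq M_b$ is \emph{special} if it is disjoint from $M_b^\circ$, or if there is a point of $X_t$ which belongs to the cycle of every point of $Z$.
\end{definition}

\begin{lemma}\label{special}
Fix $V_0>0$. If $j$ is large and $t\in S_j$ is very general, then for all $b$ over $t$ every irreducible subvariety $Z\subsetneq M_b$ of volume at most $V_0$ is special.
\end{lemma}

\begin{proof}
First let $t$ be very general in $S$. We claim that every irreducible $Z\subsetneq M_b$ is then special. Suppose that $Z$ meets $M_b^\circ$. If $Z$ dominated $\Sym^rX_t$, its preimage under the generically finite meromorphic map $P_k(X_t^r)\dashrightarrow M_b$ would contradict Theorem \ref{noODE}. So the image of $Z$ is a proper subvariety of $\Sym^rX_t$ whose general cycle is reduced. By Lemma \ref{product} all its cycles have a common point. This proves the claim.

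Now consider the relative cycle space of the family $(M_b)$. Since the fibres are K\"ahler, its components are proper over $B$ \cite[\S5]{DP}, hence over $S$. By Bishop's theorem, the cycles of volume at most $V_0$ over $\overline{S'}$ lie in a compact set. So they meet only finitely many irreducible components. Those components that do not map onto $S$ map into a proper analytic subset $\Sigma\subset S$. For $j$ large, $\Sigma$ contains no component of $S_j$.

Let $t\in S_j\setminus\Sigma$ and let $Z$ be as in the statement. Then $Z$ belongs to a component that maps onto $S$. By Baire's theorem, $Z$ is a limit of cycles lying over very general points of $S$. Choose an irreducible component $Z_\nu$ of each of these cycles. A subsequence converges to a nonzero cycle of dimension $\dim Z$ supported in $Z$, so its support is $Z$. Each $Z_\nu$ is special by the claim. Both conditions in the definition pass to limits, so $Z$ is special.
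\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Take a nonzero holomorphic vector field on $\PP^1$. The $k$-jets of $R$ along its flow define a lift $\tilde R:\PP^1\to M_b$ and a nonzero section of $\tilde R^*\OO(-p)$. So $\xi\cdot\tilde R\leq0$. By \eqref{degree} it now suffices to show that $\beta\cdot\tilde R\geq0$.

The general point of $\tilde R$ lies in $M_b^\circ$, and no point of $X_t$ belongs to all the cycles $R(z)$. Hence $\tilde R$ is not contained in any special subvariety.

By compactness there is an $\eta>0$ such that $\theta-\eta\omega_M$ has positive Morse integral for all $(b,\alpha)\in\mathcal K$. For $\alpha=\alpha_j$ its class is a real combination of Chern classes. So Theorem \ref{morse}(1) gives a current $T\in\beta$ with $T\geq\eta\omega_M$. The curvature of $\omega_M$, the Lelong numbers of $T$, and the intersection numbers of $\beta$ and $\omega_M$ are bounded by constants that depend only on $\mathcal K$ and $\epsilon$.

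Suppose that $\beta\cdot\tilde R<0$. By Theorem \ref{lelong}(1), $\tilde R$ lies in $E_{c_*}(T)$ for a uniform constant $c_*>0$. The sets $E_c(T)$ with $c>0$ rational have countably many irreducible components in all. Choose a point $y$ of $\tilde R$ that lies only on those components which contain $\tilde R$.

Let $m=\dim M_b$ and let $c_l$ be the numbers of Theorem \ref{lelong}(2) at $y$. Since $c_1=0$ and $c_{m+1}\geq c_*$, there is an $l$ with $c_{l+1}-c_l\geq c_*/m$. Choose a rational number $c$ with $c_l+c_*/2m<c<c_{l+1}$. Then $E_c(T)$ has a component $Z$ of codimension $l$ through $y$. It contains $\tilde R$ by the choice of $y$. By Theorem \ref{lelong}(2), its volume is at most a constant $V_0$ that does not depend on $j$, $b$ or $C$. Lemma \ref{special} now says that $Z$ is special, a contradiction.
\end{proof}

\section{Proofs of Theorems B and C}

For each of the two theorems, the polarized manifolds that violate the conclusion form a countable union of constructible subsets of the moduli space. This follows from the existence of relative Hilbert schemes. If the theorem were false, there would be components $\mathcal M_j$ with $q(H)\to\infty$, each containing a nonempty Zariski open set of such manifolds. Apply Lemma \ref{lattice} to these components. It then suffices to prove the conclusion for $(X_t,h_j)$, where $j$ is large and $t\in S_j$ is very general. We carry out the constructions of the last section for each of the gonalities $1,\dots,r$.

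\begin{proof}[Proof of Theorem B]
Let $\ell$ be the number of points of $R^{-1}(F)$. These points include all the branch points of the pencil on the normalization of $C$. So Riemann--Hurwitz gives
\begin{equation}\label{RH}
g(C)-1\leq r\ell .
\end{equation}

If $n=1$, the symmetric product has canonical singularities. So $K_{Y_b}-E^{(r)}$ is effective and supported on $F$, and $\mult_xC\leq K_{Y_b}\cdot R$.

If $n\geq2$, the symmetric product is Gorenstein with trivial canonical bundle. It is terminal by the Reid--Tai criterion, since a nontrivial permutation has age at least $n$. So $K_{Y_b}\geq F_{\rm red}$, and $\ell\leq K_{Y_b}\cdot R$.

In both cases the result follows from Theorem \ref{key}, applied with $\epsilon/r$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Write $X=X_t$ and $\alpha=\alpha_j$. Resolve the map by a birational morphism $\mu:\tilde X\to X$, and suppose that the general fibre of $\tilde X\to V$ has covering gonality at most $r$. Then $\tilde X$ is covered by a family of curves of gonality at most $r$ lying in fibres. Let $\tilde C$ be a general member and let $C$ be its image in $X$. Since the family is covering, $\tilde C$ has nonnegative degree on effective divisors, and $K_{\tilde X}\cdot\tilde C\leq2g(C)-2$.

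Let $\tilde D$ be the pullback of a general very ample divisor on $V$, and put $D:=\mu_*\tilde D$. As $X$ has Picard rank one, $D\equiv\lambda\alpha$ for some $\lambda>0$. Let $\nu$ be the largest multiplicity of $D$ at a point of $X$. Then the pair $(X,D/\nu)$ is log canonical. Write
$$K_{\tilde X}=\sum k_iG_i,\qquad\mu^*D=\tilde D+\sum d_iG_i,$$
where the $G_i$ are the exceptional prime divisors. Then $k_i\geq1$ and $d_i\leq\nu(k_i+1)\leq2\nu k_i$. Since $\tilde D\cdot\tilde C=0$, we get
\begin{equation}\label{konno}
\lambda\deg C=\sum d_i\,G_i\cdot\tilde C\leq4\nu\,(g(C)-1).
\end{equation}

Let $n\geq2$. The Lelong numbers of positive currents in $\alpha$ are bounded by a constant $A$ that depends only on $\mathcal K$. So $\nu\leq A\lambda$. By \eqref{konno} and the inequality of Theorem B(2), we get $1\leq4A\epsilon$.

Let $n=1$. Then $V$ is a rational curve, and we may take for $\tilde D$ a general fibre. So $D$ has gonality at most $r$ and $\lambda=\deg D$. The inequality of Theorem B(1) gives $\nu\leq\epsilon\lambda$. By \eqref{degree} and \eqref{RH}, we have $g(C)-1\leq A\deg C$ with $A=r/\lambda_1$. Again \eqref{konno} gives $1\leq4A\epsilon$.

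In both cases $A$ does not depend on $\epsilon$ or $j$. Taking $\epsilon<1/(4A)$ and then $j$ large gives a contradiction.
\end{proof}

\end{document}
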